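# Branched covers of spheres with no BLD metrization and no quasiregular model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and $m\ge2$ we construct a branched cover $F\colon S^n\to S^n$ of degree $m$ that is not BLD for any Ahlfors $n$-regular, linearly locally contractible source metric, whatever metric is chosen on the target. Moreover, $\phi\circ F\circ\psi$ is not quasiregular for any homeomorphisms $\phi,\psi$. The first statement removes the fixed round target from the counterexamples of Guo–Williams and Zhong to Question 27 of Heinonen and Semmes. The second answers their Question 28 in the negative in every dimension $n\ge 3$.

## 1. Introduction

A *branched cover* is a continuous, open, discrete, sense-preserving map. Its *branch set* is the set where it is not a local homeomorphism. All metrics on $S^n$ are required to induce the usual topology, and balls are open.

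A metric is *linearly locally contractible* (LLC) if, for some $\lambda$ and all small $r$, every ball of radius $r$ contracts in the concentric ball of radius $\lambda r$. It is *quasiconvex* if any two points are joined by a path of length at most a fixed multiple of their distance. A branched cover $f$ is *BLD* if, for some $L$ and every path $\gamma$,
$$L^{-1}\operatorname{length}(\gamma)\le \operatorname{length}(f\circ\gamma)\le L\operatorname{length}(\gamma).$$

By Stoïlow's theorem, every branched cover of $S^2$ is a rational map up to a homeomorphism. Heinonen and Semmes [HS] asked two related questions about branched covers $f\colon S^n\to S^n$, $n\ge3$.

* **Question 27.** Is there an Ahlfors $n$-regular LLC metric on the source for which $f$ is BLD onto the round sphere?
* **Question 28**, in the formulation of Heinonen's ICM address [He, Problem 4]. Are there homeomorphisms $\phi,\psi$ of $S^n$ such that $\phi\circ f\circ\psi$ is quasiregular?

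### Previous results

Guo and Williams [GW] answered Question 27 negatively, using covers whose branch values have positive volume. Zhong [Z, Theorem 1.2 and Corollary 1.6] constructed degree-two covers with porous branch values that are not BLD onto the round sphere for any quasiconvex LLC source metric. Both obstructions depend on the metric of the target. Indeed, Zhong's maps are a standard winding map followed by a homeomorphism, so a change of target coordinates makes them BLD and quasiregular.

For Question 28, Heinonen and Rickman gave a cover of $S^3$ that no homeomorphism of the source alone makes quasiregular ([HR]; see [He, §7]). Kauranen, Luisto and Tengvall [KLT] gave a cover of Euclidean space with no quasiregular reparametrization, but it is quasiregular on every ball. Luisto and Prywes [LP] obtained a partial positive answer for covers with polyhedral branch values. To my knowledge, Question 28 has remained open in every dimension $n\ge3$.

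In a related direction, Freedman and Starbird [FS] showed that ramified Bing involutions of the round $S^3$ can have arbitrarily bad modulus of continuity in all coordinates. Those involutions fix a 2-sphere, so their orbit maps are not branched covers of spheres.

### New results

Call a branched cover $F\colon S^n\to S^n$ a *cyclic cover of degree $m$* if it is the orbit map of an action of $\mathbb Z/m$ that fixes a topological $(n-2)$-sphere $B$ pointwise and is free off $B$. The branch set is then $B$.

**Theorem A.** *For every $n\ge3$ and $m\ge2$ there is a cyclic cover $F\colon S^n\to S^n$ of degree $m$ with the following properties.*

1. *Let $d$ be an LLC metric that is either Ahlfors $n$-regular, or doubling and quasiconvex. Then $F\colon(S^n,d)\to(S^n,d')$ is not BLD for any metric $d'$.*
2. *For no homeomorphism $\phi$ is there a quasiconvex LLC source metric making $\phi\circ F$ BLD onto the round sphere.*
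3. *For no homeomorphisms $\phi,\psi$ is $\phi\circ F\circ\psi$ quasiregular.*
4. *No nontrivial deck transformation of $F$ is Hölder continuous in any doubling LLC metric.*

Part 2 gives the conclusion of [Z, Theorem 1.2] for a whole topological equivalence class of maps, in every degree. Part 1 answers Question 27 negatively even when both metrics may be chosen. Part 3 answers Question 28 negatively.

In fact, no prescribed form of quantitative control can be achieved. A *gauge* is a pair $(\omega,\Lambda)$, where $\omega$ is an increasing homeomorphism of $[0,\infty)$ and $\Lambda\colon(0,\infty)\to[1,\infty)$ is nonincreasing. Given a cyclic cover, call a source metric *$(\omega,\Lambda)$-controlled* if there is a group $T$ of deck transformations, of prime order, such that for all sufficiently small $r$:

* **(C1)** every ball of radius $r$ contracts in the concentric ball of radius $\omega(r)$;
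* **(C2)** the sphere is covered by at most $\Lambda(r)$ balls of radius $r$;
* **(C3)** $\operatorname{dist}(x,B)\le r$ implies $\operatorname{diam}(Tx)\le\omega(r)$.

**Theorem B.** *For every $n\ge3$, $m\ge2$ and every gauge $(\omega,\Lambda)$, there is a cyclic cover $S^n\to S^n$ of degree $m$ that has no $(\omega,\Lambda)$-controlled metric.*

### Method

Given a sequence $\mathbf N=(N_1,N_2,\dots)$ of positive integers, Section 2 constructs a cyclic cover $F_{\mathbf N}$ for which $\pi_1(S^n\setminus B)$ maps onto the group $G$ of a grope with surfaces of genus $N_j$ at stage $j$. Section 3 shows that certain chains of subgroups of $G$ must have rank at least $N_j$ after $2j$ steps. Section 4 shows that a controlled metric produces such a chain, with ranks bounded in terms of the gauge. This obstruction involves only the fundamental group, so it survives suspension.

The construction follows the ideas of Bing [Bi1, Bi2] and Montgomery–Zippin [MZ] on wild periodic homeomorphisms. For gropes and ramification see [C, D]. The idea of defeating a prescribed modulus by rapid ramification appears in [FS], where the argument uses Euclidean three-dimensional geometry. We replace that argument with Sections 3 and 4.

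## 2. The construction

Fix $\mathbf N$. A *word of level $j$* is a sequence $w=(w_1,\dots,w_j)$ with $1\le w_k\le 2N_k$, and we write $|w|=j$. Its *children* are the words $(w,i)$ of level $j+1$, and its *descendants* are the words extending it.

Let $\Pi_j$ be the free group on symbols $x_w$, $|w|=j$. With $[a,b]=aba^{-1}b^{-1}$, define $\Pi_{j-1}\to\Pi_j$ by
$$x_w=\prod_{i=1}^{N_j}[x_{w,2i-1},x_{w,2i}],\qquad |w|=j-1. \tag{2.1}$$
This is a free product of injective homomorphisms, so it is injective. Put $G=\bigcup_j\Pi_j$. By (2.1), $G$ is perfect.

**Proposition 2.1.** *For $n\ge3$ and $m\ge2$ there is a cyclic cover $F_{\mathbf N}\colon S^n\to S^n$ of degree $m$ whose branch set $B$ admits an epimorphism $\theta\colon\pi_1(S^n\setminus B)\to G$.*

### 2.1. Arches

In this subsection all balls, spheres and embeddings are piecewise linear. Let $\beta$ be a circle. For $m\ge1$ form the joins
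$$Q=\beta*[0,1],\qquad \Sigma_m=\beta*(\mathbb R/2m\mathbb Z).$$
Then $Q$ is a 3-ball whose boundary is divided by $\beta$ into two hemispheres, and $\Sigma_m$ is a 3-sphere.

The map $t\mapsto\operatorname{dist}(t,2\mathbb Z)$ induces a *folding map* $\Sigma_m\to Q$. It exhibits $\Sigma_m$ as $2m$ copies of $Q$, called *chambers*, glued cyclically along hemispheres. The translation $t\mapsto t+2$ generates an action of $\mathbb Z/m$ that fixes $\beta$ and is free elsewhere. Its orbit map is the natural map $\Sigma_m\to\Sigma_1$, which commutes with folding.

Put
$$D=[-1,1]^2,\qquad J=[-1,1]\times\{0\},\qquad Z=D\times[0,1].$$
An *arch in $Q$* is an embedding $e\colon Z\to Q$ with
$$e^{-1}(\partial Q)=D\times\{0,1\},\qquad e^{-1}(\beta)=J\times\{0,1\}.$$
Its *core* is $e(\{0\}\times[0,1])$, and its *meridian* is $e(\partial D\times\{\frac12\})$. An *arch in $Z$* is defined in the same way, with $J\times\{0,1\}$ in place of $\beta$, and is required to miss $\partial D\times[0,1]$.

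Consider the polygonal arcs in $Z$ with successive vertices
$$(-\tfrac12,0,0),\ (0,0,\tfrac35),\ (\tfrac12,0,0)$$
and
$$(-\tfrac12,0,1),\ (0,-\tfrac12,\tfrac45),\ (0,0,\tfrac25),\ (0,\tfrac12,\tfrac45),\ (\tfrac12,0,1).$$
Thicken them to disjoint arches, called *lower* and *upper*. This is the clasp of the Alexander horned sphere, with a quarter turn that aligns the feet. The fundamental group of its complement in $Z$ is free on two meridians of the arches, and $\partial D\times\{\frac12\}$ represents their commutator [Ha, Example 2B.2].

The *$N$-pattern* consists of $N$ horizontally rescaled copies of this clasp, placed over disjoint squares in $\frac12D$ centered on $J$. It has $2N$ arches.

Let $e_\varnothing$ be an unknotted arch in $Q$. Recursively, for $|w|=j-1$, obtain the arches $e_{w,i}$ by composing $e_w$ with the arches of the $N_j$-pattern. Put
$$A_j=\bigcup_{|w|=j}e_w(Z),\qquad A=\bigcap_jA_j .$$

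**Lemma 2.2.** $\pi_1(Q\setminus A)\cong G$.

*Proof.* The closed complement of the $N$-pattern is a disk with $N$ holes times $[0,1]$, with a clasp complement attached along each inner annulus. By van Kampen's theorem its group is free on $2N$ meridians, and the outer annulus represents the product of the $N$ commutators.

Let $W_j$ be the closure of $Q\setminus A_j$. The group of $W_0$ is infinite cyclic, generated by the meridian of $e_\varnothing$. We obtain $W_j$ from $W_{j-1}$ by attaching pattern complements along the annuli $e_w(\partial D\times[0,1])$, $|w|=j-1$. Inductively, with suitable base paths, orientations and numbering of the children, $\pi_1(W_j)=\Pi_j$, each $x_w$ is a meridian of $e_w$, and the inclusions are given by (2.1).

Every compact subset of $Q\setminus A$ lies in some $W_j$. Hence $\pi_1(Q\setminus A)$ is the direct limit $G$. ∎

### 2.2. Shrinking

Fix $m\ge1$. Let $V_w$, $\Theta_w$ and $V$ be the preimages in $\Sigma_m$ of $e_w(Z)$, of its core, and of $A$. The graph $\Theta_w$ has two vertices on $\beta$, joined by $2m$ edges, one in each chamber. It lies in the interior of $V_w$, which is connected.

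The components of $V$ are the intersections of infinite nested sequences of sets $V_w$. Collapse each component to a point, obtaining $\kappa\colon\Sigma_m\to X_m$. The components of a compact set form an upper semicontinuous decomposition, so $X_m$ is compact and metrizable. We show that it is a 3-sphere.

Given disjoint closed sets $P,P'\subset\Sigma_m$, call a set *pure* if it misses at least one of them, and *neutral* if it misses both.

**Lemma 2.3.** *For every $w$ and every such pair $(P,P')$, there are $l\ge|w|$ and a homeomorphism $g$ of $\Sigma_m$, equal to the identity off $V_w$, such that $g(V_v)$ is pure for every level-$l$ descendant $v$ of $w$.*

*Proof.* Let $\mathcal H_w$ be the set of uniform limits of homeomorphisms equal to the identity off $V_w$. It is closed under composition. Purity of the finitely many compact sets $g(V_v)$ is an open condition on $g$, so it suffices to find $g\in\mathcal H_w$. Call $w$ *good* for $(P,P')$ if such $g$ and $l$ exist.

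If all children of $w$ are good, then so is $w$, because their sets $V_v$ are disjoint. Also, if $g\in\mathcal H_w$ and $w$ is good for $(g^{-1}P,g^{-1}P')$, then $w$ is good for $(P,P')$. By *applying $g$* we mean passing to this new pair.

A path with neutral endpoints has *cost* $0$ if it is neutral. Otherwise its cost is the least number of pure subpaths into which it can be cut at neutral points. This number is finite because $P$ and $P'$ are disjoint and compact. We use two moves.

*The collapse.* For each chamber $k$ choose $t_k\in[0,1]$ and a continuous nondecreasing surjection $\lambda_k\colon[0,1]\to[0,1]$ equal to $t_k$ on $[\frac13,\frac23]$. Put $\chi(x)=\max(0,2\|x\|_\infty-1)$ for $x\in D$. In the $k$th copy of $e_w(Z)$ use the map
$$(x,t)\longmapsto\bigl(\chi(x)x,\ \chi(x)t+(1-\chi(x))\lambda_k(t)\bigr).$$
These maps are the identity on $\partial D\times[0,1]$. They agree on $D\times\{0,1\}$ and preserve the two halves of $D$ cut out by $J$. They therefore glue and extend by the identity to $\Sigma_m$. Replacing $\chi$ by $\varepsilon+(1-\varepsilon)\chi$ gives homeomorphisms, so the resulting map lies in $\mathcal H_w$.

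For every child $v$ of $w$, this map sends $V_v$ into $\Theta_w$. The $k$th edge of a lower child is sent to a path that runs along the $k$th edge of $\Theta_w$ from $0$ to $t_k$ and back. For an upper child the path runs from $1$ to $t_k$ and back.

Suppose that $\Theta_w$ has neutral vertices. Write the cost of its $k$th edge in any way as $a_k+b_k$, with integers $a_k,b_k\ge0$. Take $t_k$ to be the end of the first $a_k$ pure pieces, with $t_k=0$ if $a_k=0$. After the collapse is applied, all children have neutral vertices, and the cost of their $k$th edge is at most
$$\max(0,2a_k-1)\ \text{ for lower children},\qquad \max(0,2b_k-1)\ \text{ for upper children}. \tag{2.2}$$
The saving of $1$ occurs because the two pieces at the turning point merge.

*The slide.* Suppose that $\Theta_w$ has neutral vertices and that a chosen edge has cost at least $2$. We show that an element of $\mathcal H_w$ lowers this cost by at least $1$, raises each other cost by at most $1$, and leaves the vertices neutral.

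Let $[o,z]$ be the first pure piece of the chosen edge, where $o$ is a vertex. Say it misses $P'$. Choose a nondegenerate neutral terminal subarc $[z',z]$ of it, and short neutral initial arcs $[o,z_k]$ of the other edges. Choose an open neighborhood $O\subset V_w\setminus P'$ of $[o,z']$ with
$$O\cap\Theta_w\subset[o,z)\cup\bigcup_k[o,z_k).$$
Pushing the endpoint $o$ along the polygonal arc gives a homeomorphism $h$, supported in $O$, with $h([o,z])=[z',z]$.

After $h$ is applied, the first piece of the chosen edge is neutral and merges with the second. Each $h([o,z_k])$ misses $P'$ and has neutral endpoints, so it contributes at most one new piece. The rest of $\Theta_w$ is fixed. This proves the claim.

*The induction.* If $\Theta_w$ is pure, any collapse shows that $w$ is good. Otherwise the connected set $\Theta_w$ contains a neutral point. A homeomorphism supported in the interior of $V_w$ then moves both vertices to neutral points. So we may assume that the vertices are neutral.

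Let $c$ be the largest edge cost and $s$ the number of edges of cost $c$. We induct lexicographically on $(c,s)$, for all words and pairs at once. If $c=0$ or $(c,s)=(1,1)$, then $\Theta_w$ is pure. Three cases remain.

* *$c\ge2$ is even.* Collapse with all $a_k,b_k\le c/2$. By (2.2), every edge of every child has cost at most $c-1$.
* *$c$ is odd and $s\ge2$.* On edges of cost less than $c$, take $a_k,b_k\le(c-1)/2$. On one edge of cost $c$ take $(a_k,b_k)=(\frac{c+1}2,\frac{c-1}2)$, and on the other such edges take the reverse. After the collapse, each child has all costs at most $c$ and fewer than $s$ edges of cost $c$.
* *$c\ge3$ is odd and $s=1$.* Collapse as in the previous case. In each child one edge has cost at most $c$ and all the others have cost at most $c-2$. If the cost $c$ occurs, a slide inside that child makes all its costs at most $c-1$.

In each case all children are good by induction. Hence $w$ is good. ∎

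**Lemma 2.4.** *$X_m$ is homeomorphic to $S^3$ for every $m\ge1$.*

*Proof.* Fix metrics on $\Sigma_m$ and $X_m$. By Bing's shrinking criterion [D, §5], it suffices to find, for each $\varepsilon>0$, a homeomorphism $h$ of $\Sigma_m$ such that $\kappa h$ is $\varepsilon$-close to $\kappa$ and all sets $h(\kappa^{-1}(x))$ have diameter less than $\varepsilon$.

Along every infinite nested sequence, $\operatorname{diam}\kappa(V_w)\to0$. By König's lemma there is a level $j$ at which all these diameters are less than $\varepsilon$. Any homeomorphism supported in $\bigcup_{|w|=j}V_w$ and preserving each of these sets satisfies the first requirement.

Cover $\Sigma_m$ by finitely many closed sets of diameter less than $\varepsilon/3$, and list all disjoint pairs $(P,P')$ among them. Start with $h=\mathrm{id}$ at level $j$, and treat the pairs in turn. For the current pair, apply Lemma 2.3 to $(h^{-1}P,h^{-1}P')$ in every $V_w$ of the current level. Precompose $h$ with the resulting homeomorphisms, and pass to a sufficiently deep level. Purity for the earlier pairs is preserved.

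At the final level every $h(V_w)$ is pure for every listed pair, so it has diameter less than $\varepsilon$. ∎

### 2.3. Proof of Proposition 2.1

Each $V_w\subset\Sigma_m$ is the full preimage of the corresponding set in $\Sigma_1$. Thus the action of $\mathbb Z/m$ descends to $X_m$, with orbit space $X_1$.

The set $V_w\cap\beta$ consists of two arcs, and both arcs of any child lie in one of them. Hence each component of $V$ meets $\beta$ in a point or an arc. So $B_3=\kappa(\beta)$ is a nondegenerate monotone image of a circle, and is therefore a circle. Moreover,
$$X_m\setminus B_3\cong\Sigma_m\setminus(\beta\cup V).$$
The action fixes $B_3$ and is free elsewhere.

Folding maps $\Sigma_m\setminus(\beta\cup V)$ to $Q\setminus A$. On the interior of one chamber, it is the inclusion of the interior of the manifold $Q\setminus A$, which is a homotopy equivalence. By Lemma 2.2, folding therefore induces an epimorphism $\pi_1(X_m\setminus B_3)\to G$.

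Now join with the identity of $S^{n-4}$, where $S^{-1}=\varnothing$:
$$F_{\mathbf N}\colon X_m*S^{n-4}\longrightarrow X_1*S^{n-4}.$$
Both spaces are $n$-spheres by Lemma 2.4. The map is the orbit map of an action of $\mathbb Z/m$, so it is continuous, open and finite-to-one. The action fixes $B=B_3*S^{n-4}\cong S^{n-2}$ and is free elsewhere.

The set $S^n\setminus B$ is dense and connected, and $F_{\mathbf N}$ restricts to an $m$-sheeted covering on it. With suitable orientations, $F_{\mathbf N}$ is thus sense-preserving of degree $m$. Finally,
$$S^n\setminus B\cong(X_m\setminus B_3)\times\mathbb R^{n-3},$$
which gives $\theta$. ∎

## 3. Chains of subgroups of $G$

Fix a prime $p$. For a group $H$ let $\Phi(H)=[H,H]H^p$, the kernel of $H\to H_1(H;\mathbb F_p)$. For $H\le G$, the group $G$ acts on the right on the coset space $H\backslash G$.

**Lemma 3.1.** *Let $H\le G$, $g\in G$ and $|w|=j-1$. Suppose that the orbit of $Hg$ under $x_w$ has finite size $k$, and that $gx_w^kg^{-1}\in\Phi(H)$. Then for each $i\le N_j$, at least one of $x_{w,2i-1}$ and $x_{w,2i}$ has an orbit of size at most $2k$ on $H\backslash G$.*

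*Proof.* We use a version of Fox's free calculus. Let $G_v$ be generated by the $x_{v'}$ with $v'$ a descendant of $v$. Then $G$ is the free product of the groups $G_v$, $|v|=j$. For each such $v$ there is a map $\partial_v\colon G\to\mathbb F_p[G]$ with
$$\partial_v(yz)=\partial_v(y)+y\,\partial_v(z),$$
which equals $y-1$ for $y\in G_v$ and vanishes on the other factors. Indeed, these formulas define a homomorphism $G\to\mathbb F_p[G]\rtimes G$ factor by factor.

Work in the right $G$-module $\mathbb F_p[H\backslash G]$, and put $\xi=Hg$ and $x=x_w$. On the stabilizer $g^{-1}Hg$ of $\xi$, the map $y\mapsto\xi\,\partial_v(y)$ is a homomorphism to an $\mathbb F_p$-vector space. It therefore vanishes on $x^k$:
$$\xi(1+x+\dots+x^{k-1})\,\partial_v(x)=0. \tag{3.1}$$

Put $a=x_{w,2i-1}$ and $b=x_{w,2i}$. Write (2.1) as $x=y[a,b]z$, where $y,z$ involve only other free factors. The vector $u=\xi(1+x+\dots+x^{k-1})y$ has support of size exactly $k$. For the factors containing $a$ and $b$, equation (3.1) reads
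$$u(a-1+aba^{-1}-ab)=0,\qquad u(ab-a+[a,b]-aba^{-1})=0.$$
Adding gives $u[a,b]=u$, that is, $uaba^{-1}=ub$. The first equation then becomes
$$u(a-1)(1-b)=0.$$

If $u(a-1)=0$, the support of $u$ is an $a$-invariant set of size $k$. Otherwise the support of $u(a-1)$ is a nonempty $b$-invariant set of size at most $2k$. ∎

**Proposition 3.2.** *Let $H_0,H_1,\dots$ be subgroups of $G$ with $x_\varnothing\in H_0$ and $H_s\le\Phi(H_{s+1})$ for all $s$. Then, for $j\ge1$, every subgroup of $G$ containing $H_{2j}$ needs at least $N_j$ generators.*

*Proof.* For each $s$ we choose a word $w$ and a coset $H_sg$ whose $x_w$-orbit has finite size $k$, with
$$s+\log_2k\le2|w|. \tag{3.2}$$
For $s=0$ take $w=\varnothing$, $g=1$ and $k=1$.

Given the choice at time $s$, let $k'$ be the size of the $x_w$-orbit of $H_{s+1}g$. It divides $k$.

* If $k'<k$, keep $w$ and $g$. Then $k'\le k/2$, so (3.2) persists.
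* If $k'=k$, then $gx_w^kg^{-1}\in H_s\le\Phi(H_{s+1})$, so Lemma 3.1 applies to $H_{s+1}$. Replace $w$ by a child whose generator has an orbit of size at most $2k$, and choose a coset in that orbit. Again (3.2) persists.

By (3.2), the level tends to infinity. Consider the step $s\to s+1$ at which it rises from $j-1$ to $j$. Then $s+1\le2j$. Lemma 3.1, used at this step, gives $N_j$ distinct words $v$ of level $j$ such that $H_{2j}$ contains a conjugate of a nontrivial power of $x_v$.

Let $H\supset H_{2j}$ be finitely generated. Choose $l\ge j$ so that $\Pi_l$ contains $H$ and these $N_j$ conjugating elements. Consider the covering graph, corresponding to $H$, of the wedge of circles labeled by the basis of $\Pi_l$.

For each of our words $v$, this graph contains a nonempty reduced closed edge path, and hence a circuit, whose labels are all descendants of $v$. Different words use disjoint sets of labels. The graph therefore has $N_j$ edge-disjoint circuits, and $H_1(H;\mathbb Z)$ has rank at least $N_j$. ∎

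## 4. What a controlled metric implies

Enlarging $\omega$ weakens (C1)–(C3), so assume $\omega(r)\ge10r$. Define
$$r_0=1,\qquad r_{i+1}=\omega^{-1}(r_i).$$
Then $r_{i+1}\le r_i/10$.

**Theorem 4.1.** *If $F_{\mathbf N}$ has an $(\omega,\Lambda)$-controlled metric, then there is an integer $C\ge1$ such that*
$$N_j\le\Lambda(r_{Cj})^2\qquad\text{for all }j\ge1.$$

Fix such a metric on the source $X=S^n$, and let $T=\langle\tau\rangle$ be the group in (C3), of prime order $p$. Below, "large" means larger than a fixed threshold depending on these data. Put
$$Y=X\setminus B,\qquad K_i=\{x:\operatorname{dist}(Tx,B)\le r_i\},\qquad Y_i=X\setminus K_i .$$
The sets $K_i$ are compact and $T$-invariant. For large $i$ and $x\in K_i$, condition (C3) gives
$$\operatorname{diam}(Tx)\le r_{i-1},\qquad \operatorname{dist}(x,B)\le r_i+r_{i-1}. \tag{4.1}$$
In particular, the open sets $Y_i$ increase to $Y$.

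### 4.1. Making the inclusion invariant

We use the standard skeletal extension argument; compare [P], [GW] and [Z, Lemma 5.1].

**Lemma 4.2.** *Let $L$ be a locally finite complex of convex cells of dimension at most $n+1$. Let $L_0$ be a subcomplex containing all vertices, and let $g\colon L_0\to X$ be continuous. Suppose each cell $\Delta$ is assigned a large integer $k(\Delta)$, such that $\operatorname{diam}g(\Delta\cap L_0)<r_{k(\Delta)}$ and $k(\Delta')\ge k(\Delta)$ for all faces $\Delta'$ of $\Delta$. Then $g$ extends continuously to $L$, with*
$$\operatorname{diam}g(\Delta)<r_{k(\Delta)-3\dim\Delta}.$$

*Proof.* Induct over the skeleta. Let $\Delta$ be a $q$-cell not in $L_0$, and put $k=k(\Delta)$. Every facet contains a vertex, so
$$\operatorname{diam}g(\partial\Delta)<r_k+2r_{k-3q+3}<r_{k-3q+2}.$$
By (C1), $g$ extends over $\Delta$ with image in a ball of radius $r_{k-3q+1}$. Such a ball has diameter less than $r_{k-3q}$. ∎

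**Lemma 4.3.** *Put $a=6n+8$. For large $i$, the inclusion $K_i\to K_{i-a}$ is homotopic relative to $B$ to a map that is constant on $T$-orbits.*

*Proof.* The maps $Y\to Y/T\to S^n\setminus F_{\mathbf N}(B)$ are coverings. Triangulate the last space subordinate to a sufficiently fine open cover, and lift. This gives a triangulation of $Y/T$ and an invariant triangulation of $Y$ in which every simplex satisfies
$$\operatorname{diam}\Delta\le\operatorname{dist}(T\Delta,B).$$
If $\Delta$ meets $K_k$, then all its translates have diameter at most $r_k$, and so $\Delta\subset K_{k-1}$.

Let $L$ be the invariant subcomplex formed by the simplices meeting $K_i$ and their faces. For a simplex $\Delta$ of $L$, let $k=k(\Delta)\ge i-1$ be the largest integer with $\Delta\subset K_k$. This number is $T$-invariant and does not decrease on passing to faces. By (4.1),
$$\operatorname{diam}(T\Delta)\le r_k+2r_{k-1}<r_{k-2}.$$

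Send each vertex of $L/T$ to one point of the corresponding orbit, and extend over $L/T$ by Lemma 4.2. Composing with $L\to L/T$ gives a map $g\colon L\to X$, constant on orbits, with $\operatorname{diam}g(\Delta)<r_{k-3n-2}$. Since $g(\Delta)$ meets $T\Delta$,
$$\operatorname{diam}(\Delta\cup g(\Delta))<r_{k-3n-3}.$$

Apply Lemma 4.2 again, to $L\times[0,1]$ and its subcomplex $L\times\{0,1\}$. We obtain a homotopy $h$ from the inclusion to $g$, with
$$\operatorname{diam}h(\Delta\times[0,1])<r_{k-6n-6}.$$
Extend $h$ to be stationary on $B$. The extension is continuous, because $k(\Delta)\to\infty$ as $\Delta$ approaches $B$.

Finally, the track of a point of $K_i$ stays within distance $r_i+r_{i-1}+r_{i-6n-7}<r_{i-a}$ of $B$. So it stays in $K_{i-a}$. ∎

### 4.2. Quantitative Smith theory

**Lemma 4.4.** *Put $b=(n+2)a$. For large $i$, every class in $H_1(Y_i;\mathbb F_p)$ that vanishes in $Y$ already vanishes in $Y_{i+b}$.*

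*Proof.* We use the Smith sequences; see [Br1, II.19]. Let $\mathcal A$ be the direct image of the constant sheaf $\mathbb F_p$ under the covering $Y\to Y/T$. Its stalks are free of rank one over
$$\mathbb F_p[T]=\mathbb F_p[\sigma]/(\sigma^p),\qquad \sigma=1-\tau.$$
Put $\nu=\sigma^{p-1}=1+\tau+\dots+\tau^{p-1}$. For $(\rho,\bar\rho)=(\sigma,\nu)$ or $(\nu,\sigma)$, the sequence
$$0\to\bar\rho\mathcal A\to\mathcal A\xrightarrow{\ \rho\ }\rho\mathcal A\to0 \tag{4.2}$$
is exact, and $\rho\nu=0$. The subsheaf $\nu\mathcal A$ consists of the invariant elements and is the constant sheaf $\mathbb F_p$.

For a sheaf $\mathcal S$ on $Y/T$ write
$$E^q_i(\mathcal S)=H^q_c\bigl((K_i\setminus B)/T;\mathcal S\bigr).$$
The spaces $(K_i\setminus B)/T$ are decreasing closed subsets of an $n$-manifold. So these groups vanish for $q>n$, and there are restriction maps $E_i^q\to E_{i+1}^q$ commuting with the long exact sequences of (4.2).

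In Čech cohomology with coefficients in $\mathbb F_p$,
$$E^q_i(\mathcal A)=\check H^q(K_i,B),\qquad E^q_i(\nu\mathcal A)=\check H^q(K_i/T,B).$$
The inclusion $\nu\mathcal A\subset\mathcal A$ induces pullback by the orbit map. Lemma 4.3 therefore gives, for large $i$,
$$\operatorname{im}\bigl(E^q_i(\mathcal A)\to E^q_{i+a}(\mathcal A)\bigr)\subset\operatorname{im}\bigl(E^q_{i+a}(\nu\mathcal A)\to E^q_{i+a}(\mathcal A)\bigr). \tag{4.3}$$

We claim that, for both choices of $\rho$ and for $0\le q\le n+1$,
$$E^q_i(\rho\mathcal A)\to E^q_{i+(n+1-q)a}(\rho\mathcal A)\quad\text{is zero}. \tag{4.4}$$
This is clear for $q=n+1$, and we induct downward. Let $u\in E^q_i(\rho\mathcal A)$. Its coboundary in $E^{q+1}_i(\bar\rho\mathcal A)$ vanishes at index $i'=i+(n-q)a$. At that index, $u=\rho_*u'$ for some $u'\in E^q_{i'}(\mathcal A)$. By (4.3), at index $i'+a$ the class $u'$ comes from $\nu\mathcal A$. Since $\rho\nu=0$, the class $u$ vanishes there. This proves (4.4).

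Combining (4.3) with (4.4) for $\rho=\nu$ shows that
$$\check H^q(K_i,B)\to\check H^q(K_{i+b},B)$$
is zero for every $q$. Poincaré–Alexander–Lefschetz duality [Br2, VI.8] gives isomorphisms
$$\check H^{n-2}(K_i,B)\cong H_2(Y,Y_i;\mathbb F_p)$$
that are natural under inclusion. Hence $H_2(Y,Y_i;\mathbb F_p)\to H_2(Y,Y_{i+b};\mathbb F_p)$ is zero.

A class in $H_1(Y_i;\mathbb F_p)$ that vanishes in $Y$ is the boundary of a class in $H_2(Y,Y_i;\mathbb F_p)$. The lemma follows. ∎

### 4.3. Counting generators

Fix a base point $y_0\in Y$.

**Lemma 4.5.** *For large $i$, the image of $\pi_1(Y_i,y_0)$ in $\pi_1(Y,y_0)$ lies in a subgroup generated by at most $\Lambda(r_{i+4})^2$ elements.*

*Proof.* By (C2), cover $Y_i$ by balls $U_1,\dots,U_M$ of radius $r_{i+4}$, each meeting $Y_i$, with $M\le\Lambda(r_{i+4})$ and $y_0\in U_1$. Let $z_k$ be the center of $U_k$.

Call a path *short* if it has diameter at most $2r_{i+2}$. By (C1), any two points at distance less than $r_{i+3}$ are joined by a short path. Whenever $k<l$ and $U_k\cap U_l\ne\varnothing$, join $z_k$ to $z_l$ by a short path. Points of $Y_i$ have distance greater than $r_i$ from $B$, so this defines a map into $Y$ of a graph with at most $M^2$ edges. Fix also a short path from $y_0$ to $z_1$. The loops of the graph at $z_1$ then determine a subgroup of $\pi_1(Y,y_0)$ with at most $M^2$ generators.

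Given a loop in $Y_i$ at $y_0$, subdivide it at points $y_0,y_1,\dots,y_t=y_0$ so that the arc from $y_s$ to $y_{s+1}$ lies in a ball $U_{k_s}$. Arrange that $k_0=1$, and put $k_t=1$. Join each $y_s$ to $z_{k_s}$ by a short path, using the fixed path for $s=0,t$.

The $s$th arc, the two joining paths, and the edge from $z_{k_s}$ to $z_{k_{s+1}}$ (constant if the indices agree) form a loop of diameter at most
$$2r_{i+4}+6r_{i+2}<r_{i+1}.$$
By (C1) it contracts in the ball of radius $r_i$ about $y_s$, which misses $B$. So the given loop represents an element of our subgroup. ∎

### 4.4. Proof of Theorem 4.1

Let $\theta\colon\pi_1(Y,y_0)\to G$ be the epimorphism of Proposition 2.1. Since $B$ is a topological $(n-2)$-sphere, Alexander duality gives $H_1(Y;\mathbb F_p)\cong\mathbb F_p$. Since $G$ is perfect, $\ker\theta$ maps onto the abelianization of $\pi_1(Y,y_0)$. So there is a loop $\mu$ that generates $H_1(Y;\mathbb F_p)$ and has $\theta(\mu)=1$.

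Choose a large $i_0$ such that $Y_{i_0}$ contains $\mu$ and a loop that $\theta$ sends to $x_\varnothing$. Let $H_s$ be the image of $\pi_1(Y_{i_0+sb},y_0)$ in $G$. Then $x_\varnothing\in H_0$.

Let $\gamma$ be a based loop in $Y_{i_0+sb}$. For some integer $k$, the loop $\gamma\mu^k$ is null-homologous mod $p$ in $Y$. By Lemma 4.4 it is null-homologous mod $p$ in $Y_{i_0+(s+1)b}$, so it represents an element of $\Phi(\pi_1(Y_{i_0+(s+1)b},y_0))$. Hence
$$\theta(\gamma)=\theta(\gamma\mu^k)\in\Phi(H_{s+1}).$$

Thus $H_s\le\Phi(H_{s+1})$ for all $s$. Proposition 3.2 and Lemma 4.5 give
$$N_j\le\Lambda(r_{i_0+2jb+4})^2 .$$
Take $C=i_0+2b+4$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem B.** Enlarge $\omega$ and define $r_i$ as in Section 4. Choose integers $N_j>\Lambda(r_{j^2})^2$. For any $C$, the inequality of Theorem 4.1 fails at $j=C$. So $F_{\mathbf N}$ has no $(\omega,\Lambda)$-controlled metric. ∎

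**Proof of Theorem A.** Take $F=F_{\mathbf N}$ with
$$N_j=2^{\,j!}.$$

*Part 4.* Suppose that a nontrivial deck transformation is Hölder continuous in a doubling LLC metric $d$. A power of it generates a group $T$ of prime order, all of whose elements are Hölder continuous and fix $B$. Thus, for some $0<\alpha<1$ and $s>0$, the metric $d$ is controlled by the gauge
$$\omega(r)=10\max(r,r^\alpha),\qquad \Lambda(r)=\max(1,r^{-s}).$$
Here $r_{i+1}=(r_i/10)^{1/\alpha}$, so $\log(1/r_i)=O(\alpha^{-i})$. Theorem 4.1 gives $j!=O(\alpha^{-Cj})$, which is false.

*Part 1.* An Ahlfors $n$-regular metric is doubling. An Ahlfors $n$-regular LLC metric on $S^n$ is also quasiconvex, as a consequence of Semmes' Poincaré inequality ([S], [BMW]; see [Z, Corollary 2.3]). So in both cases $d$ is doubling and quasiconvex.

Suppose that $F$ is $L$-BLD, and let $\tau\neq\mathrm{id}$ be a deck transformation. For every path $\gamma$,
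$$\operatorname{length}_d(\tau\circ\gamma)\le L\operatorname{length}_{d'}(F\circ\gamma)\le L^2\operatorname{length}_d(\gamma).$$
By quasiconvexity, $\tau$ is Lipschitz. This contradicts Part 4.

*Part 2.* A quasiconvex metric on $S^n$ that makes a branched cover BLD onto the round sphere is bi-Lipschitz equivalent to the pullback length metric, which is Ahlfors $n$-regular ([Z, Theorem 1.4(i),(ii)], following Guo and Williams). Such a metric is therefore doubling. Now apply Part 1, with $d'$ the pullback of the round metric by $\phi$.

*Part 3.* Suppose that $f=\phi\circ F\circ\psi$ is $K$-quasiregular. It has multiplicity at most $m$. The $K_O$-inequality and Poletskiĭ's inequality [R, Theorems II.2.4 and II.8.1] give, for the conformal modulus of any path family $\Gamma$,
$$\operatorname{Mod}(\Gamma)\le mK\operatorname{Mod}(f\Gamma),\qquad \operatorname{Mod}(f\Gamma)\le K\operatorname{Mod}(\Gamma).$$
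Let $\tau\neq\mathrm{id}$ be a deck transformation of $F$, and put $\tau'=\psi^{-1}\tau\psi$. Since $f\circ\tau'=f$,
$$(mK^2)^{-1}\operatorname{Mod}(\Gamma)\le\operatorname{Mod}(\tau'\Gamma)\le mK^2\operatorname{Mod}(\Gamma).$$
So $\tau'$ is a quasiconformal homeomorphism of the round sphere, and hence is Hölder continuous [V, §18]. Then $\tau$ is Hölder continuous in the round metric transported by $\psi$. This contradicts Part 4. ∎

**Remark.** None of (C1)–(C3) can be omitted from Theorem B. For any cyclic cover, any two of them can be achieved with $\omega$ linear and $\Lambda$ polynomial in $1/r$.

* The round metric satisfies (C1) and (C2).
* The pullback length metric is Ahlfors regular and deck-invariant, so it satisfies (C2) and (C3).
* For (C1) and (C3), take any deck-invariant metric $d_0$. Choose positive numbers with $t_0>\operatorname{diam}(S^n,d_0)$ and $t_{i+1}\le t_i/10$, such that balls of radius $t_{i+1}$ contract in the concentric balls of radius $t_i$. The piecewise linear function $\eta$ with $\eta(t_i)=2^{-i}$ and $\eta(0)=0$ is concave. Then $\eta\circ d_0$ is a deck-invariant LLC metric.
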